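\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{quest}{Question}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\x{\times}
\def\bd{\partial}
\def\sm{\smallsetminus}
\def\Lam{\Lambda}
\def\Sig{\Sigma}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\def\W{\mathcal{W}}
\def\ssw{\mathrm{SW}}
\def\sw{\mathcal{SW}}
\def\tX{\widetilde{X}}
\def\tL{\widetilde{L}}

\title[An exotic $\R^4$ with a compact quotient]{Nullhomologous surgery and an exotic $\R^4$\\ which covers a closed $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed smooth $4$-manifold whose universal cover is homeomorphic but not diffeomorphic to $\R^4$. The smooth structure of the cover is detected by surgery on a nullhomologous torus. As a second application of this torus, we obtain closed aspherical $4$-manifolds with infinitely many smooth structures.
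\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

There are uncountably many smooth manifolds homeomorphic to $\R^4$, and only countably many closed smooth $4$-manifolds. Most exotic $\R^4$'s are therefore not the universal cover of any closed manifold. Whether a single one of them is such a cover is an old problem (see \cite[Problem 4.79]{Kirby}).

\begin{quest} Can an exotic $\R^4$ cover a closed smooth $4$-manifold?
\end{quest}

We show that the answer is yes. The closed manifold which we construct is orientable and has a word hyperbolic fundamental group. (See Theorem~\ref{Main}.) The same tools give a closed aspherical $4$-manifold with infinitely many smooth structures. All of them arise from surgery on one nullhomologous torus, and no two have diffeomorphic finite covers. (See Theorem~\ref{Infinite}.)

Gompf found exotic $\R^4$'s which cover noncompact manifolds \cite{Gactions}, and Taylor found many which cover no other manifold \cite{Taylor}. For closed aspherical $4$-manifolds, the closest earlier result is due to Davis, Hayden, Huang, Ruberman, and Sunukjian \cite{DHHRS}. They used the reflection trick of Davis \cite{D83} to produce homeomorphic pairs which are not diffeomorphic. We borrow from them the strategy of detecting a smooth structure in an infinite cover that is a boundary sum of chambers.

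Exotic $4$-spheres have very recently been proposed (see \cite{Circle, Conditional}), and connected sum with these is a possible source of examples of both kinds. We make no use of them, and our examples do not arise in that way. A connected sum of $\R^4$ with homotopy spheres is exhausted by homotopy balls, whereas our $\R^4$ contains a torus which no smooth $3$-sphere surrounds. Likewise, the members of our infinite family stay distinct after sums with homotopy spheres.

Our starting point is an idea of Fintushel and Stern \cite{Pin}. Doubling an essential torus, in the manner of Bing or Whitehead, gives nullhomologous tori whose surgeries still change Seiberg-Witten invariants. These tori lie in a small piece of the ambient manifold, and the piece may reappear in manifolds which have no essential torus to double. We use the Whitehead double $\Lam$ of an elliptic fiber, together with a piece $Z\supset\Lam$ which Gompf isolated in his work on infinite order corks \cite{Gcork}. The manifold $Z$ is the product of a knot exterior and an interval. We shall find it, and $\Lam$, inside a contractible covering space.

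Attaching a Casson handle to a slice disk exterior such as $Z$ is a familiar way to build an exotic $\R^4$ \cite{BG, EHL, Gactions}. The simplest Casson handle is a chain of identical kinky handles. The chain is periodic, but the resulting manifold is not, because $Z$ sits at one end. Our remedy is to insert a copy of $Z$ at every stage and to continue the chain in both directions. The result covers a compact $4$-manifold $X$ with the homotopy type of a circle, and its interior is still homeomorphic to $\R^4$. Any finite part of the chain can be reembedded so that all but one of the copies of $Z$ disappear, and it then fits into a symplectic manifold in which surgery on the remaining $\Lam$ changes the Seiberg-Witten invariant. Finally, the reflection trick disposes of the boundary of $X$.

The pieces $Z$ and $C$ of Section~\ref{White} are Gompf's; we derive what we need about them. To our knowledge, the periodic chain and the divisibility invariant of Section~\ref{More} are new. Throughout, we pass freely between smooth and PL $4$-manifolds, and $\natural$ denotes boundary connected sum.

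\section{The reflection trick}\label{Reflect}

We begin by recalling the construction of \cite{D83}; see also \cite[Chapter 11]{Dbook}. Let $X$ be a compact oriented aspherical $4$-manifold with nonempty boundary, and set $G=\pi_1(X)$. By Przytycki and \'Swi\c{a}tkowski \cite{PS}, $\bd X$ has a PL triangulation $L$ which is flag and has no squares, i.e.\ every $4$-cycle of edges has a diagonal. Let $S$ be its vertex set, and let $X_s\subset\bd X$ be the $3$-cell dual to $s\in S$. Then
\[ M(X)=\bigl((\Z/2)^S\x X\bigr)\big/\sim,\qquad (v,x)\sim(v+s,x)\ \text{ for } x\in X_s, \]
is a closed orientable aspherical $4$-manifold. The copies of $X$ are its \emph{chambers}, and $(\Z/2)^S$ permutes them transitively. Their fundamental groups inject, and we call the conjugates of the images \emph{chamber groups}.

Let $\tX$ be the universal cover of $X$. The induced triangulation $\tL$ of $\bd\tX$ is again flag with no squares. Let $\W$ be the right-angled Coxeter group generated by the vertices of $\tL$, where adjacent vertices commute. The universal cover $\U$ of $M(X)$ is built from $\W\x\tX$ by the same rule as above. The group $\Gamma=\W\rtimes G$ acts on $\U$, and $\pi_1(M(X))$ is the kernel of the natural map $\Gamma\to(\Z/2)^S$.

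\begin{lem}\label{sum} Let $H$ be a subgroup of $G$. Every compact subset of $\U/H$ lies in the interior of a finite union of chambers of the form
\[ (\tX/H)\,\natural\,\tX\,\natural\cdots\natural\,\tX, \]
where the summands may have either orientation.
\end{lem}
\begin{proof} Write $|w|$ for word length in $\W$. If $w\ne1$, the generators $s$ with $|ws|<|w|$ span a simplex of $\tL$. The chamber $w\tX$ meets the other chambers of length at most $|w|$ exactly in the union of the cells dual to these generators, and this union is a $3$-ball \cite{D83}.

The action of $H$ on $\W$ preserves length. It is free on $\W\sm\{1\}$, because an element fixing $w$ permutes the finitely many generators occurring in $w$, while $G$ is torsion free and acts freely on $\tL$. So the chambers of $\U/H$ are one copy of $\tX/H$ and infinitely many copies of $\tX$. They are embedded, being components of preimages of chambers of $M(X)$.

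Take the finitely many chambers which meet the given compact set. Enlarge this collection until it contains $ws$ whenever it contains $w$ and $|ws|<|w|$; it remains finite. If we adjoin its members in order of length, each is attached along a $3$-ball.
\end{proof}

We will use Lemma~\ref{sum} together with an elementary remark. If $W\subset E$ and $W'\subset E'$ are compact codimension $0$ submanifolds with boundary in closed oriented manifolds, then the embedding of $W$ extends to an embedding of $W\natural W'$ in $E\#\pm E'$.

\begin{lem}\label{group} The group $\Gamma$ is hyperbolic relative to $G$. Consequently, every $\Z^2$ subgroup of $\pi_1(M(X))$ lies in a chamber group, and $\pi_1(M(X))$ is word hyperbolic if $G$ is.
\end{lem}
\begin{proof} We check Bowditch's definition \cite{Bow} for the Cayley graph of $\W$. The group $\Gamma$ acts on this graph with vertex stabilizers conjugate to $G$, finite edge stabilizers, and finitely many orbits of edges. The graph is the $1$-skeleton of a simply connected $4$-dimensional cube complex whose vertex links are copies of $\tL$. Since $L$ is flag with no squares, the link condition holds for $L$, and hence for its cover $\tL$, when the cubes are given the metric of a small regular hyperbolic cube \cite[4.2.C]{Gromov}. So the complex is $\mathrm{CAT}(-1)$ and the graph is hyperbolic.

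It remains to see that an edge $e$ lies on only finitely many circuits of length at most $k$. A word of length at most $k$ which is trivial in $\W$ can be reduced to the empty word by cancellations and at most $k^2$ commutations. So such a circuit is the mod $2$ boundary of at most $k^2$ squares. Divide these squares into classes which are connected through common edges. The boundaries of the classes are cycles with no edges in common; so one of them is the entire circuit. Each edge lies on finitely many squares, since $\tL$ is locally finite. Hence only finitely many such classes contain $e$.

The two consequences are standard properties of relatively hyperbolic groups \cite{Osin}.
\end{proof}

\section{Whitehead doubling a fiber}\label{White}

Let $\Lam$ be a framed torus in a $4$-manifold, with meridian $\mu$, and let $w$ be a simple loop on $\Lam$ with pushoff $w'$. As in \cite{Pin}, \emph{$1/n$-surgery} on $\Lam$ with respect to $w$ reglues a neighborhood of $\Lam$ so that $\mu+nw'$ bounds a disk. We denote the result by a subscript $n$; the case $n=0$ changes nothing.

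Let $E$ be closed and simply connected with $b^+>1$. We write $\ssw_E(\kappa)$ for the Seiberg-Witten invariant of a characteristic class with $\kappa^2=2e(E)+3\,\mathrm{sign}(E)$, and $\sw_E=\sum\ssw_E(\kappa)\exp(\kappa)$. The following facts are all that we need.

\begin{itemize}
\item[(SW1)] Connected sum with a homotopy sphere does not change $\sw_E$ \cite{KMT}.
\item[(SW2)] If $E$ is symplectic, then $\sw_E\ne0$ \cite{Taubes}.
\item[(SW3)] If $F\subset E$ is a surface of genus $g\ge1$ and self-intersection $0$, and $|\kappa\cdot F|>2g-2$, then $\ssw_E(\kappa)=0$ \cite{KM}.
\item[(SW4)] Let $T\subset E$ be a homologically essential torus which is a regular fiber of a cusp neighborhood and has simply connected complement. Put $t=\exp(T)$. Knot surgery on $T$ using a knot $J$ yields a manifold homeomorphic to $E$ with invariant $\sw_E\cdot\Delta_J(t^2)$. For the elliptic surfaces, $\sw_{E(k)}=(t-t^{-1})^{k-2}$ when $k\ge 2$ \cite{KL4M}.
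\item[(SW5)] Suppose that $\Lam$ lies in a compact contractible $C\subset E$, that $w'$ is nullhomologous in $C\sm\Lam$, and that $C_n$ is contractible. Identify $H^2(E_n)=H^2(E\sm C)=H^2(E)$. Then $\ssw_{E_n}(\kappa)=\pm\ssw_E(\kappa)+nc$, where $c$ is an integer, a sum of invariants of the $0$-surgery \cite{MMS, RevEng}.
\end{itemize}

View $E(k)$ as a Lefschetz fibration with monodromy $(\tau_a\tau_b)^{6k}$, where $a$ and $b$ are the factor circles of the fiber. It has a section $\sigma$ of self-intersection $-k$ which misses the thimbles. Each thimble has framing $-1$ relative to the framing of its boundary given by the fiber. A neighborhood of a regular fiber $T$ is $S^1\x V$, where $S^1$ is the circle $a$ and $V$ is a solid torus with core $b$.

It is convenient to see $V$ as the exterior of an unknot in $S^3$. Let $\Theta\subset S^3$ be a Heegaard torus with a bicollar. Let $\Delta_+$ and $\Delta_-$ be meridian disks of the two solid tori, whose boundaries $c_+$ and $c_-$ meet once. Choose a $(1,1)$-curve $\hat\delta\subset\Theta$ meeting each of $c_\pm$ once. Let $O\subset\Theta$ be a small open disk centered on $\hat\delta$ and missing $c_\pm$, and put
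\[ \Sig=\Theta\sm O,\qquad \delta=\hat\delta\cap\Sig. \]
Extend the arc $\delta$ slightly into $O$ at both ends to get an arc $\delta'\subset\hat\delta$. The rectangle $\Delta_0=\delta'\x[-\epsilon,\epsilon]$ in the bicollar is bounded by an unknot $J$ disjoint from $\Sig$, and we let $V$ be the exterior of $J$. Note that:
\begin{itemize}
\item $\Delta_0\cap V$ is a meridian disk of $V$, and it meets $\Sig$ transversely in $\delta$;
\item $J$ meets each of $\Delta_\pm$ once, so $\Delta_\pm\cap V$ is an annulus from $c_\pm$ to a copy of $b$ in $\bd V$;
\item there is an arc $\rho$ in the closure of $O$ which runs from a point $p\in\bd\Sig$ to $\bd V$ and misses $\Delta_0$.
\end{itemize}
We identify $S^1\x V$ with the fiber neighborhood so that $\sigma$ meets it in $\{\theta_0\}\x(\Delta_0\cap V)$, and so that the two copies of $b$ and the end of $\rho$ lie in three different fibers.

Let $w\subset\Sig$ be a curve parallel and close to $\bd\Sig$, and set $\Lam=S^1\x w$, framed by $S^1\x\Sig$. This is the Whitehead double of $T$ considered in \cite[\S3]{Pin}. Surgery on $\Lam$ will always be with respect to $w$.

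\begin{lem}\label{twist} The result of $1/n$-surgery on $\Lam$ is knot surgery on $T$ using a knot $J_n$ with $\Delta_{J_n}(t^2)=1\pm n(t-t^{-1})^2$. The sign does not depend on $n$.
\end{lem}
\begin{proof} The curve $w$ bounds a disk in $\Theta$ which meets $J$ in two points of opposite sign. So $1/n$-surgery on $w$ turns $V$ into the exterior of the knot $J_n$ obtained by giving these two strands $n$ full twists, and it preserves the longitude. The oriented resolution of a crossing in the twist region is the Hopf link $\hat\delta\x\{\pm\epsilon\}$. By the skein relation, the Conway polynomial of $J_n$ is $1\pm nz^2$.
\end{proof}

Next we find a small piece of $E(k)$ containing $\Lam$. Choose $\theta_+,\theta_-\in S^1$ distinct from each other and from $\theta_0$. Cap off the annuli $\{\theta_\pm\}\x(\Delta_\pm\cap V)$ with thimbles for $b$, and cap off $S^1\x\rho$ with a thimble for $a$, using disjoint paths in the base. We obtain three disjoint disks $D_+$, $D_-$, and $D$. They miss $\sigma$, and they meet $S^1\x\Sig$ only in their boundaries $\{\theta_\pm\}\x c_\pm$ and $S^1\x\{p\}$.

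Use $D_+$ and $D_-$ to surger the $3$-manifold $S^1\x\Sig$ ambiently, and call the result $P$. The vector field along the $S^1$ factor frames the annuli $\{\theta_\pm\}\x(\Delta_\pm\cap V)$. It restricts to the framing by $\Sig$ at one end and to the framing by the fiber at the other. So both surgery coefficients are $\pm1$ relative to $\Sig$, and $P$ is the mapping torus of $\tau_{c_+}^{\pm1}\tau_{c_-}^{\pm1}$. In other words, $P$ is the exterior of a trefoil or figure eight knot, with meridian $S^1\x\{p\}$. Let
\[ Z=P\x[-1,1] \]
be a thin neighborhood of $P$. The torus $\Lam\subset P\x\{0\}$ is parallel to $\bd P$. The pushoff of $w$ bounds a fiber surface in $P\sm\Lam$. The disk $D$ is attached to $Z$ along a meridian in $\bd P$, with framing $-1$ relative to the product framing. Let $C$ be the union of $Z$ and a neighborhood of $D$.

\begin{prop}[cf.\ \cite{Gcork}]\label{cork} Each $C_n$ is contractible, and the identity map of the boundary extends to a homeomorphism $C_n\to C$. Furthermore, $\sigma$ meets $C$ in a single properly embedded disk.
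\end{prop}
\begin{proof} Since the meridian generates $H_1(P)$ and normally generates $\pi_1(P)$, the manifold $C$ is contractible. Surgery on $\Lam$ amounts to cutting $Z$ along $P\x\{0\}$ and regluing by a power of a Dehn twist along $\Lam$. Undoing this twist on $P\x[0,1]$ gives a diffeomorphism $Z_n\to Z$ which is the identity on $\bd P\x[-1,1]$. So $C_n$ is abstractly diffeomorphic to $C$. By Freedman \cite{F}, a homeomorphism between the boundaries of compact contractible $4$-manifolds extends over the interiors. Finally, $\sigma\cap C=\{\theta_0\}\x\delta\x[-1,1]$.
\end{proof}

\section{Blocks and towers}\label{Blocks}

A \emph{block} is a compact oriented $4$-manifold $B$ with two disjoint parametrized solid tori $\bd_-B$ and $\bd_+B$ in its boundary, subject to the following condition. If $\widehat B$ is the result of attaching a $2$-handle along $\bd_+B$, then
\[ (\widehat B,\bd_-B)\cong(D^2\x D^2,S^1\x D^2), \]
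compatibly with the parametrization and orientation. Write $BB'$ for the manifold obtained by gluing $\bd_+B$ to $\bd_-B'$. It is again a block, and $B\subset\widehat B\cong B^4$. Let $\bd_0B$ be the closure of the rest of $\bd B$, and let $\ell_\pm$ and $\mu_\pm$ be the longitudes and meridians of $\bd_\pm B$. Filling $\bd_0B$ along $\ell_+$ gives $D^2\x\bd D^2$. Therefore
\begin{equation}\label{side}
\pi_1(\bd_0B)/\langle\!\langle\ell_+\rangle\!\rangle\ \text{ is generated by $\mu_-$, and $\ell_-$ is trivial in it.}
\end{equation}

We need three blocks. The first is the trivial block $S^1\x D^2\x[0,1]$. The second is $Z$. Choose disjoint meridional annuli $A_\pm\subset\bd P$, where $A_+$ has core $S^1\x\{p\}$, and let $\bd_\pm Z=A_\pm\x[-1,1]$ with the product framing. Attaching a $3$-dimensional $2$-handle to $P$ along $A_+$ gives a $3$-ball, in whose boundary $A_-$ is an annulus. So $Z$ is a block.

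The third is Casson's kinky handle $\K$ with one positive double point \cite[\S6.1]{GS}. Here $\bd_-\K$ is the attaching region, framed so that the immersed core disk has homological self-intersection $0$, and $\bd_+\K$ is the standard framed tip. Recall that $\K\cong S^1\x B^3$, with $\bd_+\K$ the product of $S^1$ and a disk in $\bd B^3$. Recall also that $(\K,\bd_-\K)$ is homotopy equivalent to $(D^2\vee S^1,\bd D^2)$. Hence for any block $B$ we have $B\K\simeq\widehat B\vee S^1$, and so
\begin{equation}\label{circle}
\text{$B\K$ is a homotopy circle generated by $\ell_+$, and $B\to B\K$ is nullhomotopic.}
\end{equation}

\begin{lem}\label{erase} The block $Z$ embeds in the trivial block by a map which identifies $\bd_\pm Z$ with the two ends, preserving their parametrizations.
\end{lem}
\begin{proof} View $P$ as the exterior of a knotted arc in a $3$-ball, so that the annulus $A$ bounding the tube around the arc contains $A_+$ and $A_-$. By Zeeman's theorem \cite{Zeeman}, the $1$-twist spin of this arc is an unknotted $2$-sphere in $S^4$. Its exterior is $S^1\x B^3$, where the circles $S^1\x\{pt\}$ in the boundary are the meridians. The part of the exterior swept out during a short time interval is a copy of $P\x[-1,1]$. It meets the boundary in $A\x[-1,1]$, the union of the meridians over a disk. So $\bd_\pm Z$ are the products of $S^1$ with two disjoint disks in $\bd B^3$. Now identify $B^3$ with $D^2\x[0,1]$ so that these disks are the ends.
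\end{proof}

\begin{lem}\label{reembed} For each $r\ge0$, the block $(Z\K)^{2r+1}$ embeds in $Z\K^{r+1}$ so that the torus $\Lam$ in the middle copy of $Z$ is sent to $\Lam$.
\end{lem}
\begin{proof} Apply Lemma~\ref{erase} to all of the other copies of $Z$. This embeds $(Z\K)^{2r+1}$ in $\K^rZ\K^{r+1}$. Gluing $\K$ to a manifold along $\bd_+\K$ just adds a collar to a solid torus in the boundary. So $\K^rZ\K^{r+1}\cong Z\K^{r+1}$, by a diffeomorphism which is the identity near $\Lam$.
\end{proof}

We now show that surgery on $\Lam$ remains effective after a tower of any height has been attached to $Z$.

\begin{prop}\label{tower} For each $k\ge0$, the block $Z\K^k$ embeds in a closed simply connected $4$-manifold $E^k$ with $b^+>1$, so that the numbers $\max_\kappa|\ssw_{E^k_n}(\kappa)|$ are unbounded as $n\to\infty$. Here each surgered manifold $E^k_n$ is homeomorphic to $E^k$.
\end{prop}
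\begin{proof} Write $E^0=E(2)$ as the fiber sum of two copies of $E(1)$, and let $\gamma$ be the circle in the base over which the sum is formed. Put $T$, $Z$, and a cusp neighborhood of $T$ in the first half. Choose the thimble in $D$ so that its path crosses $\gamma$ once and ends in the second half. We construct by induction a simply connected symplectic manifold $E^k$ which contains the first half of $E(2)$, the section $\sigma$, the tower $Z\K^k$, and:
\begin{enumerate}
\item a disk $D_k$ attached to $Z\K^k$ along the core of $\bd_+$, with framing $-1$;
\item a homologically essential torus $R_k$, isotopic to a Lagrangian torus, which meets $D_k$ transversely once and misses the tower, the first half of $E(2)$, and $\sigma$;
\item a disk $D_k'$ which misses the tower and $D_k$, and meets $R_k$ exactly in $\bd D_k'$, an essential simple loop on $R_k$; its framing relative to $R_k$ is $-1$.
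\end{enumerate}

For $k=0$, take $D_0=D$ and $R_0=b\x\gamma$, where $b$ avoids the section. This torus is Lagrangian in the product neck. It is essential because it meets once the sphere formed from two thimbles for $a$, one in each half. Let $D_0'$ be a thimble for $b$ over a path running from $\gamma$ into the second half and missing the path of $D$.

Suppose that we have the data for $k$. Trivialize a neighborhood of $R_k$ as $T^2\x D^2$ so that $D_k$ meets it in $\{pt\}\x D^2$ and $D_k'$ meets it in $b\x(\text{a radius})$. Use this trivialization to form the fiber sum $E^{k+1}$ of $E^k$ and $E(1)$, matching $D_k$ with the section of $E(1)$. By (2), the torus $R_k$ is symplectic for some symplectic form on $E^k$. So $E^{k+1}$ is symplectic, and we may take the form to be a product on the neck \cite[Lemma 1.6, Theorem 1.4]{Gsum}.

The punctured disk $D_k$ and the punctured section join to form a disk with framing $-2$. Let $N$ be a nodal fiber of $E(1)$ whose vanishing cycle is $a$ along a path $\eta$ starting at the end of the radius. Orient $N$ so that it meets our disk positively, and resolve this intersection. The result is an immersed disk with one positive double point and relative self-intersection
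\[ -2+2+N\cdot N=0. \]
Its regular neighborhood is a copy of $\K$ attached with the correct framing; so we have embedded $Z\K^{k+1}$.

The tip of this $\K$ is the curve $b$ in a fiber near $N$, with the framing given by the fiber. To see this, recall that a neighborhood of $N$ is $T^2\x D^2$ with a $-1$-framed $2$-handle along $a$. Cancel that handle in the Borromean diagram for $T^2\x D^2$. This leaves the Whitehead link diagram of a self-plumbed sphere, in which $b$ is the $0$-framed meridian of the dotted circle \cite[\S\S6.1, 8.2]{GS}.

Let $D_{k+1}$ be the union of the annulus $b\x\eta$ with what remains of $D_k'$. It satisfies (1). Let $\gamma'$ be a circle in the base of the new neck, parallel to its ends, and set $R_{k+1}=a\x\gamma'$, where $a$ avoids the section. This torus meets $D_{k+1}$ once and has the disjointness properties in (2). It is Lagrangian. It is essential because it meets once the sphere obtained by capping off $D_k'$ with a thimble for $b$ in $E(1)$. Finally, let $D'_{k+1}$ be a thimble for $a$ in $E(1)$, over a path which starts on $\gamma'$, misses $\eta$, and ends at another critical value. The normal bundle of this thimble along its boundary is spanned by the $b$ and $\gamma'$ directions. So the framings given by the fiber and by $R_{k+1}$ agree, and (3) holds.

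The complement of a fiber in $E(1)$ is simply connected. By Van Kampen's theorem and induction, $E^k$ and $E^k\sm T$ are simply connected. Each fiber sum raises $b^+$ by $2$, and $T$ is essential because it meets $\sigma$ once. So Lemma~\ref{twist} and (SW4) give
\[ \sw_{E^k_n}=\sw_{E^k}\pm n\,(t-t^{-1})^2\,\sw_{E^k}. \]
By (SW2), $\sw_{E^k}\ne0$. Since the group ring of $H^2(E^k)$ has no zero divisors, the coefficient of $n$ is nonzero.
\end{proof}

\section{An exotic $\R^4$ with a compact quotient}\label{Exotic}

Let $X$ be the compact oriented $4$-manifold obtained from the block $Z\K$ by gluing $\bd_+$ to $\bd_-$. Its infinite cyclic cover is a doubly infinite chain
\[ \tX=\cdots Z\K\,Z\K\,Z\K\cdots \]
of copies of $Z\K$ indexed by the integers. Write $W[i,j]$ for the union of the copies numbered $i$ through $j$. By \eqref{circle}, the inclusion $W[i,j]\to W[i,j+1]$ is nullhomotopic. Hence $\tX$ and each $W[i,\infty)$ are contractible. In particular $X$ is aspherical, $\pi_1(X)=\Z$, and $\tX$ is the universal cover.

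\begin{lem}\label{ends} The interior of a finite boundary sum $\tX\natural\cdots\natural\tX$ is homeomorphic to $\R^4$.
\end{lem}
\begin{proof} Consider the following property of a contractible $4$-manifold $\Omega$ with boundary: it is exhausted by compact sets $W$ for which $N(W)=\bd\Omega\cup\overline{\Omega\sm W}$ is connected and simply connected. After adding an open collar to $\Omega$, we see that its interior is then exhausted by compact sets whose complements are homotopy equivalent to the spaces $N(W)$. So the interior is simply connected at infinity, and it is homeomorphic to $\R^4$ by Freedman \cite[Corollary 1.2]{F}.

The property passes to boundary sums. Indeed, if $W_1$ and $W_2$ are large enough to contain the $3$-ball along which the sum is formed, then $N(W_1\cup W_2)$ is obtained from $N(W_1)$ and $N(W_2)$ by deleting this open $3$-ball from each and gluing along $S^2$.

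It remains to check the property for $\Omega=\tX$ and $W=W[-r,r]$. Here
\[ N(W)=W(-\infty,-r-1]\ \cup\ \bd_0W\ \cup\ W[r+1,\infty), \]
and consecutive pieces meet in tori. Let $\ell_\pm$ and $\mu_\pm$ be the longitudes and meridians of $\bd_\pm W$. The third piece is contractible and contains $\ell_+$. By \eqref{side}, the fundamental group of the union of the last two pieces is generated by $\mu_-$, and $\ell_-$ is trivial in it. By \eqref{circle}, the fundamental group of the first piece is generated by $\ell_-$. The loop $\mu_-$ bounds a disk in that piece. So $N(W)$ is simply connected.
\end{proof}

\begin{thm}\label{Main} The manifold $M(X)$ is a closed orientable smooth $4$-manifold with word hyperbolic fundamental group, and its universal cover $\U$ is homeomorphic but not diffeomorphic to $\R^4$. More precisely, every compact subset of $\U$ has a neighborhood which embeds smoothly in $\R^4$, but $\U$ contains a smooth torus which is not surrounded by any smoothly embedded $3$-sphere.
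\end{thm}
\begin{proof} The fundamental group is hyperbolic by Lemma~\ref{group}, since $G=\Z$. By Lemmas~\ref{sum} and \ref{ends}, $\U$ is an increasing union of open subsets homeomorphic to $\R^4$. By Brown's theorem \cite{Brown}, it is itself homeomorphic to $\R^4$.

Lemma~\ref{sum} also shows that every compact subset of $\U$ lies in the interior of a compact submanifold
\[ W=W[-r,r]\,\natural\,W[-r,r]\,\natural\cdots\natural\,W[-r,r], \]
whose first summand lies in the base chamber $\tX$. Each summand is a block and so embeds in $B^4$. Thus $W$ embeds in $\R^4$.

Let $\Lam$ be the Whitehead torus in the copy of $Z\K$ numbered $0$ in the base chamber. Suppose that $\Lam$ lies inside a compact region $Y\subset\U$ bounded by a smooth $3$-sphere. Since $\U$ is contractible, $Y$ is a homotopy ball. Choose $W$ as above to contain $Y$. By Lemma~\ref{reembed} and Proposition~\ref{tower}, the first summand of $W$ embeds in $E=E^{r+1}$, taking $\Lam$ to the torus of that proposition. The other summands embed in $S^4$; so this embedding extends to all of $W$.

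It follows that $E=E'\#S$, where $S$ is a homotopy sphere and $\Lam$ lies in the summand $S$. Hence $E_n=E'\#S_n$. Because $E_n$ is homeomorphic to $E$, the manifold $S_n$ is simply connected with $b_2=0$; so it too is a homotopy sphere. By (SW1), the largest value of $|\ssw_{E_n}|$ is independent of $n$. This contradicts Proposition~\ref{tower}.

Every compact subset of the standard $\R^4$ is surrounded by a round sphere. So $\U$ is not diffeomorphic to $\R^4$.
\end{proof}

\section{More exotic aspherical manifolds}\label{More}

So far we have used surgery on $\Lam$ only as a test. In this section we use it to change the smooth structure of a closed aspherical manifold. The difficulty is to distinguish infinitely many manifolds by looking at noncompact covers. We do this with the divisibility that is visible in (SW5).

Let $F_g$ be a closed orientable surface of genus $g\ge1$. Let $e\subset C$ be the disk $\sigma\cap C$ of Proposition~\ref{cork}, with tubular neighborhood $e\x D^2$. Choose $d$ disjoint disks $e_i\subset F_g$. Form $X(g,d)$ from $F_g\x D^2$ and $d$ copies of $C$ by identifying $e_i\x D^2$ with $e\x D^2$ in the $i$th copy. Let $X(g,d)_n$ be the result of $1/n$-surgery on all $d$ copies of $\Lam$. These manifolds have three properties that we shall use.

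\begin{itemize}
\item[(a)] Each $X(g,d)_n$ is homotopy equivalent to $F_g$. A connected $d$-fold cover of $X(g,1)_n$ has the form $X(g',d)_n$. The universal cover is exhausted by compact contractible submanifolds, namely those lying over large disks in $\widetilde F_g$.

\item[(b)] The manifold $X(g,1)$ embeds in $E(2g)$. To see this, resolve the intersections of $\sigma$ with $g$ regular fibers which miss $C$. This gives a surface $F$ of genus $g$ with $F\cdot F=0$, $F\cdot T=1$, and $F\cap C=e$. The union of $C$ and a tubular neighborhood of $F$ is $X(g,1)$.

\item[(c)] The manifold $X(g,d)_n$ embeds in the connected sum of $X(g,1)_n$ with homotopy spheres, inducing an isomorphism on $H_2$. To see this, form the homotopy sphere $C_n\cup_\bd\overline C$ and remove the copy of $e\x D^2$ in $\overline C$. What remains is a homotopy ball with boundary $\bd(e\x D^2)$. It contains $C_n$, which meets the boundary in $\bd e\x D^2$. Substitute such a ball for $e_i\x D^2$ in $X(g,1)_n$, for $i=2,\dots,d$.
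\end{itemize}

Now let $U$ be any open $4$-manifold which is homotopy equivalent to some $F_g$, $g\ge1$, and let $z$ be a cycle generating $H_2(U)$. Define $\mathcal S(U)$ to be the set of integers $s\ge0$ with the following property. For every compact codimension $0$ submanifold $W\subset U$ containing $z$, there are an embedding of $W$ in a closed simply connected oriented manifold $E$ with $b^+>1$, and a class $\kappa$, such that
\[ |\kappa\cdot z|>2g-2\qquad\text{and}\qquad|\ssw_E(\kappa)|=s. \]
The embedding need not preserve orientation. Any two choices of $z$ are homologous up to sign in a compact set; so $\mathcal S(U)$ depends only on the diffeomorphism type of $U$. Let $m(U)$ be the nonnegative generator of the ideal of $\Z$ generated by $\mathcal S(U)$.

By (SW1), $m(U)$ does not change if $U$ is summed with a locally finite family of homotopy spheres. Indeed, embeddings of $W$ in $E$ correspond to embeddings of $W\#S$ in $E\#S$.

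Fix $g\ge1$ and let $M=M(X(g,1))$. Choose one chamber of $M$. For $n\ge0$, let $M_n$ be the result of $1/n$-surgery on the torus $\Lam$ in that chamber. By Proposition~\ref{cork}, $M_n$ is homeomorphic to $M$ by a homeomorphism which preserves the chambers. So Lemmas~\ref{sum} and \ref{group} apply to $M_n$, with $X(g,1)_n$ in place of $X(g,1)$ in the chosen chamber.

\begin{prop}\label{divis} Let $U$ be the cover of $M_n$ corresponding to a subgroup of finite index in a chamber group. Then $m(U)=n$ if the chamber is the surgered one, and $m(U)=0$ otherwise.
\end{prop}
\begin{proof} Put $\nu=n$ in the first case and $\nu=0$ in the second. By (a), $U$ contains a chamber $X(g',d)_\nu$ whose inclusion is a homotopy equivalence. We take $z$ in this chamber.

Suppose that $X(g',d)_\nu$ is embedded in $E$, and that $|\kappa\cdot z|>2g'-2$. Undo the $d$ surgeries to get a manifold $E'\supset X(g',d)$. It is simply connected, since we have only exchanged contractible pieces. In $E'$ the class of $z$ is represented by a surface of genus $g'$ and self-intersection $0$. So $\ssw_{E'}(\kappa)=0$ by (SW3). Applying (SW5) $d$ times, we see that $\ssw_E(\kappa)$ is a multiple of $\nu$. Thus $\mathcal S(U)\subset\nu\Z$.

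It remains to show that $\nu\in\mathcal S(U)$. By Lemma~\ref{sum} and (a), any compact $W\subset U$ lies in a boundary sum of $X(g',d)_\nu$ with compact contractible manifolds. Each of the latter embeds in its double, which is a homotopy sphere. By (b) and (c), $W$ therefore embeds in the connected sum of $E(2g')_\nu$ with homotopy spheres. Under this embedding $T\cdot z=\pm1$, where $T$ is a fiber missing $C$. By Lemma~\ref{twist}, (SW1), and (SW4), the Seiberg-Witten invariant of the ambient manifold is
\[ (t-t^{-1})^{2g'-2}\bigl(1\pm\nu(t-t^{-1})^2\bigr). \]
The class $\kappa=2g'\,T$ satisfies $|\kappa\cdot z|=2g'$, and its coefficient is $\pm\nu$.
\end{proof}

\begin{thm}\label{Infinite} The manifolds $M_n$, $n\ge0$, obtained by surgery on the nullhomologous torus $\Lam\subset M$, are closed, aspherical, and mutually homeomorphic.
\begin{enumerate}
\item If $g=1$, no two of them have diffeomorphic finite covers.
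\item If $g\ge2$, their fundamental group is word hyperbolic, and each is diffeomorphic to only finitely many of the others.
\end{enumerate}
Both conclusions persist after each $M_n$ is summed with an arbitrary homotopy sphere.
\end{thm}
\begin{proof} Let $g=1$, and suppose that $M_k$ and $M_n$ have a common finite cover $N$, where $k>0$. Intersect $\pi_1(N)$ with the group of the surgered chamber of $M_k$. This gives a subgroup isomorphic to $\Z^2$, and the corresponding cover $U$ has $m(U)=k$ by Proposition~\ref{divis}. But $U$ also covers $M_n$. By Lemma~\ref{group}, $\pi_1(U)$ lies in a chamber group of $M_n$, necessarily with finite index. So $m(U)$ is $0$ or $n$, and therefore $k=n$.

Now let $g\ge2$. Then $\pi_1(M)$ is hyperbolic by Lemma~\ref{group}. A hyperbolic group has only finitely many conjugacy classes of subgroups isomorphic to a given finitely presented one-ended group \cite{Delzant}. So $M_n$ has finitely many covers with fundamental group $\pi_1(F_g)$, and the values of $m$ on these covers form a finite set. This set is a diffeomorphism invariant of $M_n$, and it contains $n$ by Proposition~\ref{divis}. This proves (2).

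Summing $M_n$ with a homotopy sphere changes each cover by a locally finite family of homotopy spheres, and so it leaves the values of $m$ unchanged.
\end{proof}

\section{Final remarks}

In Theorem~\ref{Infinite} the smooth structures are separated by covers with surface fundamental group, and we have said nothing about their universal covers. In Theorem~\ref{Main} the universal cover is exotic, but we have not produced a second smooth structure on the quotient. It would be interesting to combine the two phenomena.

\begin{quest} Is there a closed $4$-manifold, covered by the standard $\R^4$, which contains a nullhomologous torus whose surgeries preserve the homeomorphism type and have infinitely many different exotic $\R^4$'s as universal covers?
\end{quest}

\end{document}
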